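\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\Per}{\operatorname{Per}}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{maincor}[thm]{Corollary}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}

\title{Uniqueness of the maximal entropy measure\\ for all strongly dissipative H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that there is $b_0>0$ such that every real H\'enon map with positive entropy and Jacobian of modulus less than $b_0$ has a unique measure of maximal entropy. No parameter is excluded, and $b_0$ does not depend on the entropy. Up to a period which is a power of two, the measure is Bernoulli and exponentially mixing. It satisfies the central limit theorem and describes the distribution of the saddle periodic points of large exponent. The same holds for all $C^r$-H\'enon-like diffeomorphisms when $r>2$, and for $r=2$ away from the Chebyshev parameter. At that parameter we show that uniqueness fails for $r=2$.
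\end{abstract}

\section*{Introduction}

An invariant probability measure has \emph{maximal entropy} if its entropy equals the topological entropy. A mixing hyperbolic basic set carries exactly one such measure, which mixes exponentially fast and is the limit distribution of the periodic points \cite{Bow,KH}. For the quadratic maps $P_a(x)=x^2+a$, Hofbauer \cite{Hof} showed that uniqueness needs no hyperbolicity assumption: it holds whenever the entropy is positive. We prove the two-dimensional counterpart of this fact.

A \emph{H\'enon-like diffeomorphism} is an embedding of $[-3,3]^2$ into $\R^2$ of the form
\[
f_{a,B}(x,y)=(x^2+a+y,\,0)+B(x,y),
\]
with $B$ small. Measures, periodic points and the topological entropy $h(f)$ refer to the maximal invariant set of the square. The H\'enon map corresponds to $B=(0,bx)$. Two kinds of results are available for these maps.

\paragraph{Selected parameters.}
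For attractors of Benedicks--Carleson type \cite{BC}, Wang and Young \cite{WY} obtained a measure of maximal entropy. Berger \cite{Ber} proved its uniqueness for the \emph{strongly regular} $C^2$-H\'enon-like diffeomorphisms. He also proved that it is equidistributed on the periodic points, finitarily Bernoulli and exponentially mixing, and that it satisfies the central limit theorem. Strongly regular maps are obtained by parameter exclusion, with $a>-2$ close to $-2$ and $B$ small with respect to $a+2$. Senti and Takahasi \cite{ST} treated the parameter at which the horseshoe first bifurcates.

\paragraph{General surface diffeomorphisms.}
A $C^\infty$ surface diffeomorphism with positive entropy has at least one ergodic measure of maximal entropy, by Newhouse \cite{New}. Buzzi, Crovisier and Sarig proved that there are finitely many, and only one on a transitive attractor \cite{BCS1}, and that they are exponentially mixing up to a period \cite{BCS3}. Burguet \cite{Bur1} related them to periodic points. In class $C^r$, existence \cite{Bur2} and finiteness \cite{BCS1} hold when the entropy exceeds $1/r$ times the growth rate of $\|Df^n\|$. Uniqueness is then an open property \cite{BLY}. For transitive diffeomorphisms there is at most one such measure, with no threshold \cite{LT}.

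\medskip
These results do not decide uniqueness at an arbitrary parameter. A H\'enon map need not be transitive on its attracting set. Openness cannot be used at $B=0$, where the map is not invertible. Moreover the entropy can be arbitrarily small.

\begin{thm}[Main result]\label{main}
Let $r\ge2$ be a real number and let $\mathcal A\subset[-3,1]$ be compact. If $r=2$, assume that $-2\notin\mathcal A$. There is $b>0$ such that every H\'enon-like diffeomorphism $f=f_{a,B}$ with $a\in\mathcal A$, $\|B\|_{C^r}\le b$ and $h(f)>0$ has the following properties.
\begin{enumerate}
\item[(1)] It has a unique measure of maximal entropy $\nu$.
\item[(2)] There is a power of two $d$ such that $\nu=\frac1d\sum_{i<d}f^i_*\nu_0$, where $(f^d,\nu_0)$ is Bernoulli and exponentially mixing. The measure $\nu$ satisfies the central limit theorem.
\item[(3)] Let $\Per_n^\chi$ be the set of fixed points of $f^n$ with a Lyapunov exponent at least $\chi$. For every $\chi<h(f)$ close enough to $h(f)$, as $n\to\infty$ along the multiples of $d$,
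\[
\frac1n\log\#\Per_n^\chi\to h(f),\qquad \frac1{\#\Per_n^\chi}\sum_{z\in\Per_n^\chi}\delta_z\rightharpoonup\nu .
\]
\end{enumerate}
If $a\le-1.55$, then $d=1$.
\end{thm}

\emph{Exponential mixing} means that the correlations of any two H\"older functions decay exponentially. The \emph{central limit theorem} says that $n^{-1/2}\sum_{i<n}\psi\circ f^i$ converges in law to a possibly degenerate Gaussian, for every H\"older $\psi$ of mean zero.

\begin{maincor}\label{henon}
There is $b_0>0$ such that, for all $a\in\R$ and $0<|b|<b_0$, the H\'enon map $(x,y)\mapsto(x^2+a+y,bx)$, restricted to its bounded orbits, either has zero entropy or satisfies (1)--(3).
\end{maincor}

Indeed, for small $b$ there is no bounded orbit if $a\ge1$, and the bounded orbits form a hyperbolic horseshoe if $a\le-3$ \cite{DN}. For the other values of $a$ they lie in $[-3,3]^2$, and Theorem~\ref{main} applies with $r=3$.

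The one exception in Theorem~\ref{main} cannot be removed.

\begin{thm}\label{counter}
For every $b>0$ there is a $C^\infty$ H\'enon-like diffeomorphism $f_{-2,B}$ with $\|B\|_{C^2}\le b$ which has positive entropy and at least two ergodic measures of maximal entropy.
\end{thm}

Thus strong regularity can be dropped from the main theorem of \cite{Ber}, in the same $C^2$ class, at the price of weakening two conclusions. We do not claim that the Bernoulli isomorphism is finitary. We also count only the periodic points of large exponent. Some restriction of this kind is natural, since our class meets Newhouse domains, where the number of periodic points can grow arbitrarily fast \cite{Kal}.

\section*{Structure of the paper}

Theorem~\ref{main} is proved by contradiction, so we work with sequences of maps for which $B\to0$.

\paragraph{In Section \ref{sren},} we apply period-doubling renormalization until the entropy is of order one. The change of coordinates is that of de Carvalho, Lyubich and Martens \cite{CLM}. In class $C^2$ the renormalization fixed point is not hyperbolic \cite{CMMT}, so we use instead an explicit class of unimodal maps defined by a monotonicity condition. The maps obtained at the end converge to a unimodal map all of whose Lyapunov exponents are less than twice its entropy. This inequality is what makes $C^2$ regularity sufficient.

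\paragraph{In Section \ref{scov},} we bound the entropy of the orbits which spend long periods with weak expansion. The method comes from Yomdin \cite{Yom}, the neutral blocks of \cite{BCS2}, and above all Burguet \cite{Bur2}. We need a version whose constants do not involve $Df^{-1}$.

\paragraph{In Section \ref{smme},} we show that all ergodic measures of nearly maximal entropy are homoclinically related and that their class is strongly positively recurrent. We then count periodic points and complete the proof of Theorem~\ref{main}.

\paragraph{In Section \ref{scounter},} we prove Theorem~\ref{counter}.

\paragraph{In Appendix \ref{app},} we construct stable and unstable curves of uniform size.

\paragraph{Open questions.} Our proof gives no value for $b_0$, and it would be interesting to have one. We also do not know whether the existence of a measure of maximal entropy can fail for $a=-2$ and $C^2$-small $B$.

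\section{Renormalization}\label{sren}

\subsection{Renormalization of unimodal maps}

Let $I=[-1-\tau,1+\tau]$, where $\tau>0$ is a small constant. We consider even maps $g\colon I\to\R$ given by
\[
g(0)=1,\qquad g'(x)=-Ax\exp\Big(-\int_0^{|x|}uK(u)\,du\Big),
\]
with $A>0$ and $K$ even, bounded and measurable. Thus $xg''/g'=1-x^2K$. We call $K$ the \emph{nonlinearity} of $g$; it vanishes for quadratic maps. Put
\[
s=-g(1),\qquad p=g(s),\qquad m(x)=\frac{1-g(x)}{x^2},\qquad m(0)=\frac A2 .
\]
Suppose that $0\le K\le4c$ on $[0,1]$. Then $g(x)=\Phi(x^2)$ with $\Phi$ decreasing and $0\le-\Phi''/\Phi'\le2c$. For $0\le x\le x'\le1$ we get
\begin{gather}
1+s\le m(x')\le m(x)\le m(x')\,e^{c(x'^2-x^2)},\label{mean}\\
x|g'(x)|\le2(1-g(x)),\qquad (1-x^2)|g'(x)|\le2x\,(g(x)+s)\,e^{c(1-x^2)}.\label{slope}
\end{gather}
For the last inequality of \eqref{mean}, write $m(x')=\int_0^1|\Phi'(tx'^2)|\,dt\ge\int_0^1|\Phi'(tx^2)|e^{-2ct(x'^2-x^2)}dt$ and use the integral inequalities of Chebyshev and Jensen. The last inequality of \eqref{slope} follows from $g(x)+s=\int_{x^2}^1|\Phi'|$ and Jensen's inequality. The others express the convexity of $\Phi$.

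Let $\cM$ be the set of nondecreasing functions $[0,1+\tau]\to[0,1]$, extended evenly. Let $\cU$ be the set of maps $g$ with $K\in\cM$ and $s<1$. These maps are concave on $[-1,1]$.

We say that $g$ is \emph{renormalizable} if $s>0$ and $p>s>g(p)$. We then put
\[
Rg(x)=-g^2(-sx)/s,\qquad \hat s=-Rg(1)=g(p)/s<1 .
\]
By the chain rule, the nonlinearity of $Rg$ is
\begin{equation}\label{T}
T_gK(x)=s^2\big[K(u)+W(u)\,(1-v^2K(v))\big],\qquad u=s|x|,\quad v=g(u),\quad W(u)=\frac{|g'(u)|}{u\,g(u)} .
\end{equation}
Note that $W(0)=A\ge2(1+s)$ when $K\ge0$, and that
\begin{equation}\label{W}
(\log W)'=u\,(W-K).
\end{equation}
Hence, for $g\in\cU$ with $s>0$, the function $W$ is increasing as long as $g>0$.

\begin{lemm}\label{numbers}
A renormalizable map with $K\ge0$ on $[0,1]$ and $s<1$ has $s<0.55$. If moreover $g\in\cU$, then $p>1/2$ and $0\le T_gK\le2(1-p)/p$ on $[0,1]$. In this case $\hat s\le0.65$ implies $p>5/8$, and $\hat s\le0.55$ implies $s<0.45$ and $p>0.67$.
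\end{lemm}

\begin{proof}
By \eqref{mean}, $s<p\le1-(1+s)s^2$, so $s<0.55$. Let $g\in\cU$. We have $1-s\hat s=p^2m(p)$. Comparing $m(p)$ with $m(s)=(1-p)/s^2$ and with $m(1)=1+s$ gives
\[
s^2(1-s\hat s)\le p^2(1-p)\le\frac4{27},\qquad \frac{1-s\hat s}{1+s}\le\Pi(p):=p^2e^{(1-p^2)/4}.
\]
The function $\Pi$ increases on $[0,1]$, with $\Pi(1/2)<0.31$, $\Pi(5/8)<0.46$ and $\Pi(0.67)<0.516$.

If $s\le1/2$ then $\Pi(p)\ge1/3$. As $p>s$, we get $p>1/2$ in all cases. If $\hat s\le0.65$, the first inequality gives $s<0.47$, and then the second gives $\Pi(p)>0.47$. If $\hat s\le0.55$, they give $s<0.45$ and $\Pi(p)>0.518$.

Finally let $|x|\le1$ and $E=2(1-p)/p$. Then $K(u)\le K(v)$, and $s^2W(u)\le s^2W(s)\le E$ by \eqref{slope}. Therefore $0\le T_gK(x)\le E+K(v)(s^2-Ev^2)$. The last term is nonpositive, since $Ev^2\ge2p(1-p)\ge1-p\ge s^2$.
\end{proof}

Let $\cU_0$ be the set of renormalizable $g\in\cU$ with $s\ge1/10$ and $\hat s\le0.55$. By Helly's theorem and Lemma~\ref{numbers}, it is compact in the $C^1$ topology. On $\cU_0$ we have $s^2W(s)<0.986$ and $Wg^2\le A\le2.9\,e^{1/4}<3.73$. So we may take $\tau$ so small that, for $g\in\cU_0$ and $0\le u\le s(1+2\tau)$,
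\begin{equation}\label{margins}
u\le0.5,\quad g(u)\ge0.6,\quad W(u)\ge2.2,\quad s^2W(u)\le0.99,\quad s^2\big(1+W(u)g(u)^2\big)\le0.96 .
\end{equation}

\subsection{Lyapunov exponents of non-renormalizable maps}

For an interval map $g$ and an invariant measure $\mu$, put $\lambda(\mu)=\int\log|g'|\,d\mu$ and $\lambda(g)=\sup_\mu\lambda(\mu)$.

\begin{prop}\label{twoh}
Let $g$ be non-renormalizable, with $0<s<1$. Assume that $0\le K\le2$ on $[0,1]$, and that $K\le6/5$ on $[0,1]$ if $s\le0.65$. Then the restriction of $g$ to $[-s,1]$ satisfies
\[
h(g)\ge\tfrac12\log2\qquad\text{and}\qquad\lambda(g)<2h(g).
\]
\end{prop}

\begin{proof}
Let $t$ be the smaller of $s$ and the positive fixed point of $g$. Since $g$ is not renormalizable, $g^2(t)\ge t$, while $g^2(0)\le-t$. So $g^2$ maps each half of $[-t,t]$ over $[-t,t]$, and $h(g)\ge\frac12\log2$.

Suppose that $K\le4c$, and put $\varrho(x)=(1-x^2)e^{cx^2}$. The product of the two inequalities \eqref{slope} gives
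\[
g'(x)^2\,\frac{\varrho(x)}{\varrho(g(x))}\le D(s,c):=4\sup_{-s<y\le1}\ \frac{y+s}{y+1}\,e^{c(1-y^2)} .
\]
An ergodic measure with finite exponent charges neither $0$ nor $1$. Multiplying along a recurrent orbit, we obtain $e^{2\lambda(g)}\le D(s,c)$. The quantity $D$ increases with $s$ and $c$, and
\[
D(1,\tfrac12)=4\sqrt e<6.6,\qquad D(0.76,\tfrac12)<5.2,\qquad D(0.65,0.3)<3.9 .
\]
To check the last two bounds, note that the logarithm of the function of $y$ has second derivative at most $-2c$. At $y=0.2$, resp.\ $y=0.4$, its first derivative has modulus less than $0.01$, and the function is less than $1.293$, resp.\ $0.965$. We now show that $D<e^{4h(g)}$.

\emph{Case $s\le0.65$.} Here $D<3.9$ and $e^{4h(g)}\ge4$.

\emph{Case $p\le0$.} The image of $[-s,0]$ contains $[0,1]$, whose image contains both intervals. So $e^{4h(g)}\ge(\frac{1+\sqrt5}2)^4>6.8$.

\emph{Case $s>0.65$ and $p>0$.} From $0<p\le1-(1+s)s^2$ we get $s<0.76$ and $p<0.303$. By \eqref{mean},
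\[
1-g(p)=p^2m(p)\le p^2(1-p)\,e^{s^2/2}/s^2<0.19 .
\]
Hence $g^2(p)\le1-1.65\cdot0.81^2<0$. Let $z>z'>0$ satisfy $g(z)=0$ and $g(z')=z$. Then $p\le z'$. The intervals $J_1=[-s,0]$, $J_2=[0,z']$, $J_3=[z',z]$ and $J_4=[z,1]$ satisfy
\[
g(J_1)\supset J_3\cup J_4,\quad g(J_2)=J_4,\quad g(J_3)=J_2\cup J_3,\quad g(J_4)=J_1 .
\]
The characteristic polynomial of this graph is $x^4-x^3-x^2+x-1$, which is negative at $1.512$. So $e^{4h(g)}>1.512^4>5.2$.
\end{proof}

\subsection{Renormalization of H\'enon-like maps}

We identify $g$ with the map $(x,y)\mapsto(g(x),0)$ of $I\times[-1,1]$. As $g''$ may have jumps, $C^2$ distances are taken with essential suprema. The following fact discards the orbits which stay on one side of the critical point.

\begin{lemm}\label{monotone}
Let embeddings $F_k$ converge to $g$ in the $C^1$ topology, and suppose that $g'\neq0$ on a compact interval $I'$. For large $k$, every ergodic measure of $F_k$ carried by $I'\times[-1,1]$ sits on an orbit of period $1$ or $2$.
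\end{lemm}

\begin{proof}
Consider two distinct full orbits in this rectangle, and their difference $(\Delta x,\Delta y)$. The condition $|\Delta y|\le|\Delta x|$ is forward invariant. While it fails, $|\Delta y|$ is at least halved at each step. As the orbits are bounded in the past, the condition always holds. So the projection to the $x$-axis conjugates the maximal invariant set to a monotone map of a subset of $\R$.
\end{proof}

A $C^2$ embedding $F=(\phi,\omega)$ of $I\times[-1,1]$ is \emph{normalized} if $\varphi:=\phi(\cdot,0)$ satisfies $\varphi(0)=1$ and $\varphi'(0)=0$. Put $s(F)=-\varphi(1)$. The \emph{core} $\Lambda(F)$ is the maximal invariant set of $[-\frac{1+s(F)}2,1+\tau]\times[-1,1]$, and $h(F)$ is its entropy. If $F_k\to g$ and $s<1$, the cores accumulate only on $[-s,1]\times\{0\}$. Let $\eps(F)$ be the largest sup norm of the first and second partial derivatives of $\phi$ and $\omega$, other than $\phi_x$ and $\phi_{xx}$.

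Fix $\theta>0$ small with respect to $\tau$. Suppose that $F$ is normalized and $\theta$-close in $C^2$ to a renormalizable $g\in\cU$ with $s\ge1/10$. Write $\eps=\eps(F)$. The constants below are uniform over such maps.

We have $g(1/3)>0.7$ and $|g'(1)|\ge1+s>2s+0.4$. Hence $H(x,y)=(\phi(x,y),y)$ maps $[1/3,1+\tau]\times[-1,1]$ diffeomorphically onto a set containing the rectangle $|X|\le s(1+2\tau)$, $|y|\le1$. On this rectangle put $Y=\omega\circ H^{-1}$. Then $F\circ H^{-1}=(X,Y)$, and
\[
H\circ F^2\circ H^{-1}(X,y)=\big(\phi(F(X,Y)),\ \omega(X,Y)\big)=:(\tilde\phi,\tilde\omega).
\]
The first and second derivatives of $Y$ are $O(\eps)$. Thus $\tilde\phi=\varphi^2+O(\eps)$ in the $C^1$ norm, where $\varphi^2=\varphi\circ\varphi$, and $\tilde\phi_{XX}$ is bounded away from zero near $X=0$. So $\tilde\phi(\cdot,0)$ has a critical point $X_0=O(\eps)$, and $\tilde s:=X_0-\tilde\phi(X_0,0)=s(F)+O(\eps)$. Conjugating by $X=X_0-\tilde sx$, we obtain a normalized map $RF=(\hat\phi,\hat\omega)$.

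We have $\tilde\omega_X=\omega_x+O(\eps^2)$ and $\tilde\omega_{XX}=\omega_{xx}+O(\eps^2)$. All the derivatives of $\tilde\phi$ and $\tilde\omega$ which involve $y$ are $O(\eps^2)$. As $\tilde s<0.6$, this gives
\begin{equation}\label{step1}
\eps(RF)\le\tfrac23\eps,\qquad\sup|\hat\omega|\le\sup|\omega|,\qquad\|\hat\phi-R\varphi\|_{C^1}=O(\eps).
\end{equation}
Moreover, with $u=-s(F)x$ and $v=\varphi(u)$,
\begin{equation}\label{step2}
\hat\phi_{xx}(x,y)=-s(F)\big[\varphi'(v)\,\phi_{xx}(z)+\varphi'(u)^2\,\phi_{xx}(z')\big]+O(\eps),
\end{equation}
where $z=(X,Y)$ and $z'=F(z)$ have abscissae $u+O(\eps)$ and $v+O(\eps)$.

\begin{lemm}\label{dyn}
Let normalized maps $F_k$ converge in $C^2$ to $g\in\cU$, and let $k$ be large.
\begin{enumerate}
\item[(a)] If $s\le1/10$, then $h(F_k)=0$.
\item[(b)] Suppose that $g$ is renormalizable and that $RF_k$ is defined as above. Let $\Lambda'$ be the image of $\Lambda(RF_k)$ in the coordinates of $F_k$. Then $\Lambda'$ and $F_k(\Lambda')$ are disjoint subsets of $\Lambda(F_k)$. Their union carries all the ergodic measures of $\Lambda(F_k)$, except some which sit on orbits of period $1$ or $2$.
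\end{enumerate}
\end{lemm}

\begin{proof}
(a) If $s<0$, apply Lemma~\ref{monotone}. Otherwise, on $[-\frac18,\frac18]$ we have
\[
|(g^2)'|\le\tfrac A8\,|g'(1)|\le\tfrac18\cdot2.2\,e^{1/4}\cdot2.2<0.8 .
\]
So $F_k^2$ is a contraction of $[-\frac18,\frac18]\times[-1,1]$ into itself. Lemma~\ref{monotone} applies to the orbits of the core which avoid this rectangle.

(b) The two sets lie near $[p,1]\times\{0\}$ and $[-s,s]\times\{0\}$, which proves the first claim. Take $s'>s$ so close to $s$ that $g(s')>\max(s',\frac12)$ and $g^2(s')<s(1+\hat s)/2$. Then $F_k^2$ maps $V=[-s',s']\times[-1,1]$ into itself, near $[-s,g^2(s')]\times\{0\}$. If an ergodic measure does not charge $V$, Lemma~\ref{monotone} applies. Otherwise, by recurrence, almost every full orbit visits $V$ at every second step. The points preceding these visits have abscissa at least $g(s')-o(1)$. They lie in the domain of $H$, and they correspond to a full orbit of $RF_k$ in the rectangle defining its core.
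\end{proof}

\subsection{A priori bounds in class $C^2$}

\begin{prop}\label{bounds}
Let normalized maps $F_k$ converge in $C^2$ to a quadratic map of $\cU$. Let $j_k\ge0$ be integers such that $R^jF_k$ is $\theta$-close in $C^2$ to $\cU_0$ for all $j<j_k$. Then a subsequence of $R^{j_k}F_k$ converges in $C^2$ to a map of $\cU$.
\end{prop}

\begin{proof}
By \eqref{step1} and \eqref{step2}, the maps $R^jF_k$ with $j\le j_k$ are bounded in $C^2$, and $\sum_{j\le j_k}\eps(R^jF_k)\to0$.

\emph{Step 1: the critical point.} There are $C_1$ and $\delta_k\to0$ such that each of these maps satisfies
\begin{equation}\label{crit}
|\phi_{xx}(x,y)/A+1|\le\delta_k+C_1x^2
\end{equation}
for some $A>0$ depending on the map. Indeed, suppose that $R^jF_k$, with $j<j_k$, satisfies this bound with some $\delta\le1/2$ in place of $\delta_k$. Then $A$ is comparable to $|\phi_{xx}(0,0)|$, hence to $1$. By \eqref{step2}, $\hat\phi_{xx}=s|\varphi'(1)|\,\phi_{xx}(z)+O(x^2+\eps)$. With $\hat A=s|\varphi'(1)|A$ we get
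\[
|\hat\phi_{xx}/\hat A+1|\le\delta+C_1(x^2/2+C\eps)+C(x^2+\eps).
\]
Take $C_1=2C$. Then $\delta$ grows by $O(\eps)$ at each step, and its initial value tends to $0$ with $k$.

\emph{Step 2: the limit maps.} Pass to a subsequence such that $j_k\to j_\infty\le\infty$, and such that $R^{j_k-i}F_k$ converges in $C^1$ to an interval map $g_i$ for each integer $0\le i\le j_\infty$. Then $g_i=Rg_{i+1}$, and $g_i'(x)=-A_ix+O(x^3)$ uniformly in $i$. For $i\ge1$, the map $g_i$ is $\theta$-close to $\cU_0$. It follows that $|g_i'(x)/x|$ is bounded below uniformly in $i\geq 0$.

The maps $g_i$ are even. This is clear if $j_\infty<\infty$. Otherwise, $g_i(x)$ depends only on $g_{i+n}(t_nx)$, where $0<|t_n|\le2^{-n}$. For $x$ in the interior of $I$ and large $n$, there is $x_n=-x+O(t_n^2)$ with $g_{i+n}(t_nx_n)=g_{i+n}(t_nx)$. So $g_i(x_n)=g_i(x)$, and we let $n\to\infty$.

\emph{Step 3: convergence in $C^2$.} For $i\ge1$ let $W_i$ and $T_i=T_{g_i}$ be given by \eqref{T}. Since $g_i'(u)/u$ is an average of $g_i''$, the function $W_i$ is $O(\theta)$-close to the function $W_i^*$ of a map of $\cU_0$. By \eqref{margins}, $T_i$ is a $0.97$-contraction for the sup norm. It preserves continuity.

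For the map $R^{j_k-i}F_k$, define $K_{k,i}$ by $x\phi_{xx}(x,y)/\varphi'(x)=1-x^2K_{k,i}(x,y)$. For a continuous even function $K$ put
\[
\Delta_i(K)=\sup_{x_0>0}\ \limsup_{k\to\infty}\ \sup_{|x|\ge x_0,\ |y|\le1}|K_{k,i}(x,y)-K(x)| .
\]
By \eqref{crit}, $\Delta_i(0)$ is bounded uniformly in $i$. By \eqref{step2}, the functions $K_{k,i}$ obey the recursion \eqref{T}, evaluated at $z$ and $z'$, up to an error which tends to $0$ uniformly on $|x|\ge x_0$. Hence
\[
\Delta_i(T_{i+1}K)\le0.97\,\Delta_{i+1}(K).
\]
Let $K_i=\lim_{n\to\infty}T_{i+1}\cdots T_n0$ if $j_\infty=\infty$. Otherwise let $K_i=T_{i+1}\cdots T_{j_\infty}0$, and note that $\Delta_{j_\infty}(0)=0$. In both cases $K_i$ is continuous and $\Delta_i(K_i)=0$. Together with \eqref{crit}, this shows that $R^{j_k-i}F_k\to g_i$ in $C^2$, and that $K_i$ is the nonlinearity of $g_i$.

\emph{Step 4: monotonicity.} Replace $W_i$ by $W_i^*$ in the definition of $T_i$. The resulting operator preserves $\cM$. Indeed, for $K\in\cM$, the quantities $K(u)$, $W_i^*(u)$ and $1-v^2K(v)$ are nonnegative and nondecreasing in $|x|$. By \eqref{margins}, the image of $K$ is at most $s^2K(v)+1-v^2K(v)\le1$.

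Since the $T_i$ are uniform contractions, every $K_i$ is therefore $O(\theta)$-close to $\cM$. So $K_i\le2<W_i$, and $W_i$ is increasing by \eqref{W}. The preceding argument now applies to $T_i$ itself. Hence $K_0\in\cM$. Finally, if $j_\infty\geq1$ then $s(g_0)\le0.55+O(\theta)<1$.
\end{proof}

\begin{coro}\label{reduction}
Let normalized maps $F_k$ with $h(F_k)>0$ converge in $C^2$ to a quadratic map of $\cU$. Along a subsequence, there are $n_k\ge0$ with the following properties.
\begin{itemize}
\item The conclusion of Lemma~\ref{dyn}(b) holds for each $R^jF_k$ with $j<n_k$.
\item The maps $R^{n_k}F_k$ are bounded in $C^2$, and converge in $C^1$ to a $C^2$ map satisfying the assumptions of Proposition~\ref{twoh}.
\end{itemize}
If the quadratic map has $s\ge0.55$, then $n_k=0$.
\end{coro}

\begin{proof}
Let $j_k\le\infty$ be the first $j$ such that $R^jF_k$ is not $\theta$-close to $\cU_0$. For large $k$, the conclusion of Lemma~\ref{dyn}(b) holds for all $j<j_k$. Otherwise, by Proposition~\ref{bounds}, a sequence of counterexamples would converge to a map of $\cU$ which is $\theta$-close to $\cU_0$, hence renormalizable, contradicting that lemma.

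Thus $h(R^jF_k)=2^jh(F_k)$. As the derivatives stay bounded, $j_k$ is finite. By Proposition~\ref{bounds} we may assume that $R^{j_k}F_k\to g\in\cU\setminus\cU_0$ in $C^2$. By Lemma~\ref{dyn}(a), $s>1/10$. If $g$ is not renormalizable, take $n_k=j_k$. Otherwise $\hat s>0.55$. By Lemma~\ref{numbers}, $Rg$ then satisfies the assumptions of Proposition~\ref{twoh}, and we take $n_k=j_k+1$. The last claim also follows from Lemma~\ref{numbers}.
\end{proof}

\section{Record times and entropy}\label{scov}

In this section and the next one, $2\le r\le3$, $I$ is any compact interval, and $Q=I\times[-1,1]$. Let $g\colon I\to\R$ be a $C^2$ map with a single critical point, which is nondegenerate. We assume that the points lying on full orbits of $g$ form an interval $J\subset\operatorname{int}I$, and that
\begin{equation}\tag{H1}
h(g)\ge\tfrac12\log2\qquad\text{and}\qquad\lambda(g)<r\,h(g).
\end{equation}
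Let $f_k\colon Q\to\R^2$ be embeddings which are bounded in $C^r$ and converge to $g$ in $C^1$. Their maximal invariant sets $\Lambda_k$ accumulate only on $J\times\{0\}$. Let $L\ge2$ bound their first and second derivatives. We often write $f$ for $f_k$, with $k$ large.

By \cite{Hof}, $g|J$ has a unique measure of maximal entropy $\mu_g$. The semiconjugacy of Milnor and Thurston \cite{MT} identifies it with that of the tent map of slope $e^{h(g)}$. So $\mu_g$ is mixing if $h(g)>\frac12\log2$, and we then put $d_g=1$. Otherwise it has two mixing components for $g^2$, and we put $d_g=2$.

\begin{lemm}\label{horseshoe}
Let $\eta>0$ and let $n$ be a large multiple of $d_g$. For large $k$, the set $\Lambda_k$ contains a hyperbolic basic set of entropy at least $h(g)-\eta$ which contains a fixed point of $f_k^n$.
\end{lemm}

\begin{proof}
This is Katok's argument \cite{Kat}. We have $\lambda(\mu_g)\ge h(g)>0$. By Ledrappier \cite{Led}, along almost every backward orbit the inverse branches of the iterates of $g$ are defined on a common interval and contract it exponentially. Choose an interval $V$ and a set $Y$ of positive measure in the natural extension, lying over the middle third of $V$, such that this holds on $V$ with uniform constants. We also ask that the Shannon--McMillan--Breiman convergence for the partition into laps be uniform on $Y$.

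By mixing, the measure of $Y\cap g^{-n}Y$ is bounded below. So this set meets at least $e^{n(h(g)-\eta)}$ laps of $g^n$. Each of them gives a contracting inverse branch from $V$ into its interior. The resulting expanding Cantor set persists as a horseshoe of $f_k^n$.
\end{proof}

\subsection{Stable and unstable curves}

Fix $\lambda$ and $\chi_0$ such that
\[
\lambda(g)<\lambda,\qquad\alpha:=\lambda/r<\chi_0<h(g).
\]
By the definition of $\lambda(g)$ and compactness, some iterate satisfies $|(g^n)'|<e^{n\lambda}$ on all orbit segments in $I$. Hence there is $q_0$ such that, for large $k$,
\begin{equation}\label{growth}
\|Df^q\|\le e^{q\lambda}\quad\text{along all orbit segments in $Q$ of length $q\ge q_0$.}
\end{equation}

We consider Oseledets regular points $z\in\Lambda_k$ with a positive exponent, and put $m_j=\|Df^j|E^u(z)\|$ for $j\in\Z$. We say that $z$ is \emph{$\kappa$-expanding} if $m_j\ge\kappa^j$ for all $j\ge0$. The next two lemmas are proved in Appendix~\ref{app}. The first is of a type going back to \cite{BC}; see also \cite{CP}. Uniform unstable curves for large exponents in class $C^2$ are also used in \cite{Ghe}.

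\begin{lemm}\label{stable}
Let $0<\kappa<1$ and $M=L/\kappa$. There is $C$ such that the following holds for all small $\rho>0$, all large $k$ and every $\kappa$-expanding point $z$. Put
\[
\mathcal B(z)=\{w:\ |f^jw-f^jz|\le2\rho M^{-8j}\text{ for all }j\ge0\}.
\]
\begin{enumerate}
\item[(a)] $\mathcal B(z)$ contains a $C^1$ curve $\gamma\colon[-\rho,\rho]\to Q$ with $\gamma(0)=z$ and $|\gamma'-(0,1)|\le C\rho$.
\item[(b)] For $w\in\mathcal B(z)$, $j\ge0$ and $e_1=(1,0)$, we have $m_j/3\le|Df^j(w)e_1|\le\|Df^j(w)\|\le Cm_j$.
\item[(c)] The angle between $E^u(z)$ and the vertical is at least $1/C$.
\end{enumerate}
\end{lemm}

\begin{lemm}\label{unstable}
Let $q\ge1$, $c>0$ and $\psi=2\log\|Df|E^u\|-\frac1q\log^+\|Df^q\|$. There is $C$ such that the following holds for all small $\rho>0$ and all large $k$. If $\sum_{i=1}^j\psi(f^{-i}z)\ge cj$ for all $j\geq1$, then $W^u(z)$ contains a $C^1$ curve $\gamma\colon[-\rho,\rho]\to Q$ with $\gamma(0)=z$ whose derivative is $C\rho$-close to a unit vector of $E^u(z)$.
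\end{lemm}

We use the following form of Pliss' lemma, which is a consequence of the maximal ergodic theorem. If $\mu$ is ergodic, $\psi\le\Psi$ for a constant $\Psi$, and $c<\int\psi\,d\mu$, then
\begin{equation}\label{pliss}
\mu\Big\{z:\ \sum_{0\le i<j}\psi(f^iz)\ge cj\ \text{ for all }j\Big\}\ge\frac{\int\psi\,d\mu-c}{\Psi-c}.
\end{equation}
The same holds for backward sums. In particular, when $\mu$ has a positive exponent, the measure of the $\kappa$-expanding points tends to $1$ as $\kappa\to0$, uniformly in $\mu$ and $k$.

\subsection{Records and gaps}

Put $S(j)=\log m_j-\alpha j$. An integer $j$ is a \emph{record} of $z$ if $S(j)\ge S(i)$ for all $i\le j$. A \emph{gap} is an interval of integers $(n',n'']$ between two consecutive records. Let $T(z)$ be the first nonnegative record. Since $S(j+1)-S(j)\le\log L$, we have $S(n'')\le S(n')+\log L$ for every gap, and
\begin{equation}\label{wait}
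S(j)\ge S(i)-T(f^jz)\log L\qquad\text{for all }i\le j.
\end{equation}
Let $Z$ be the set of $\kappa$-expanding points for which $0$ is a record. By \eqref{pliss}, we can fix $\kappa$, independently of $k$, so that every ergodic measure with an exponent at least $\chi_0$ charges $Z$. We then fix $\rho$ in Lemma~\ref{stable}. For $z\in Z$, the curve of that lemma meets the axis $\{y=0\}$ at a point $\pi(z)$.

Fix a small $\eps_1>0$. An interval $V$ of the axis is \emph{$n$-regular} if $f^j(V)$ has length at most $\eps_1$ for $0\le j\le n$, and
\[
|Df^n(w)e_1-Df^n(w')e_1|\le\eps_1|Df^n(w)e_1|\qquad\text{for all }w,w'\in V.
\]

We treat two situations together. In the first, $(f_i)$ is a subsequence of $(f_k)$ and $f_*=g$. In the second, $f_i=f_*=f_k$ for all $i$, with $k$ fixed and large. Put $h_*=h(f_*)$. By Lemma~\ref{horseshoe}, $h_*>\chi_0>\alpha$ in both cases.

\begin{prop}\label{cover}
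Let $n_i\to\infty$, and let $E_i\subset Z(f_i)$ be nonempty sets of points for which $n_i$ is a record. Assume that, uniformly on $E_i$:
\begin{itemize}
\item the empirical measures at time $n_i$ converge to a measure $\mu$;
\item for each $\ell$, the proportion of $(0,n_i]$ covered by gaps of length $\ell$ converges to a number $\beta_\ell$.
\end{itemize}
Put $\beta=1-\sum_\ell\beta_\ell$. Then the least number $N_i$ of $n_i$-regular intervals which cover $\pi(E_i)$ satisfies
\[
\limsup\frac1{n_i}\log N_i\le\beta\alpha+\min\{(1-\beta)h_*,\ h_\mu(f_*)\}.
\]
In particular the left side is at most $h_*$, with equality only if $\beta=0$ and $h_\mu(f_*)=h_*$.
\end{prop}

The proof uses a version of Burguet's reparametrization lemma \cite{Bur2}. Call a $C^r$ curve $\gamma\colon[0,1]\to\R^2$ \emph{bounded} if $\|\gamma''\|+[\gamma'']\le\min|\gamma'|$. Here $[\cdot]$ is the $(r-2)$-H\"older seminorm, omitted when $r=2$. Subintervals are always reparametrized affinely by $[0,1]$. Restrictions of a bounded curve are bounded. Its speed varies by a factor at most $2$, and its length is at most twice the distance between its endpoints.

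\begin{lemm}\label{repar}
There is a constant $C$ with the following property. Let $F$ be a $C^r$ map and $\gamma$ a bounded curve of length at most $\min(1,\|F\|_{C^r}^{-1})$. Let $\bar m\ge\max(1,\sup_\gamma\|DF\|)$ and $0<m\le\bar m$. Then the set of $t$ with $m\le|(F\circ\gamma)'(t)|/|\gamma'(t)|\le em$ is covered by at most $C(\bar m/m)^{1/(r-1)}$ intervals of length at most $(m/\bar m)^{1/(r-1)}$, on each of which $F\circ\gamma$ is bounded.
\end{lemm}

\begin{proof}
Put $l=\max|\gamma'|$ and $G=(F\circ\gamma)'$. By the chain rule, $\|G'\|+[G']\le C\bar ml$. Cut $[0,1]$ into intervals whose length is a small constant times $(m/\bar m)^{1/(r-1)}$. On each of them, after reparametrization, $G=G_0+G_1$ with $G_0$ affine and $\|G_1\|,\|G_1'\|,[G_1']\le ml/100$.

On the set to be covered, $ml/2\le|G|\le eml$. So this set lies in the subinterval where $|G_0|\le3ml$. Cut the latter into $100$ equal parts. On each part which meets the set, after reparametrization, $\|G'\|+[G']\le0.08\,ml$ and $|G|\ge0.4\,ml$.
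\end{proof}

\begin{proof}[Proof of Proposition~\ref{cover}]
Let $\eta>0$ be small. The constants $C$ below depend neither on $i$, nor on $\eta$, nor on the following choices.

Choose $\ell_0\geq1$ with $\sum_{\ell>\ell_0}\beta_\ell<\eta$, and $q\ge q_0$ with $\ell_0+\log q\le\eta q$. Choose $\eps>0$ so small that Lemma~\ref{repar} applies to the maps $f_i^q$ and to curves of length at most $\eps$ through the points considered.

We use Misiurewicz's proof of the variational principle \cite[\S4.5]{KH}, applied to the shift on $Q^{\mathbb N}$. It shows that the growth rate of separated sets of orbit segments is at most the entropy of some limit of their empirical measures. So there is $n_0$ such that the orbit segments of $f_*$ of length $n_0$ in $Q$ are covered by $e^{(h_*+\eta)n_0}$ open subsets of $Q^{n_0}$ of diameter less than $\eps$. For large $i$, the same sets cover the segments of $f_i$.

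Finally choose $\ell_1\ge(q+n_0)/\eta$ very large. A gap is \emph{long} if its length exceeds $\ell_1$, and \emph{medium} if its length lies in $(\ell_0,\ell_1]$. Let $i$ be large, and write $f=f_i$ and $n=n_i$. For $z\in E_i$, the medium gaps cover at most $\eta n$ times in $(0,n]$. The long gaps cover between $(\beta-\eta)n$ and $(\beta+\eta)n$ times.

\emph{Step 1: loss of expansion.} Put $w_j=f^j(\pi(z))$ and $N=\lfloor n/q\rfloor$. For $0\le j<N$, the \emph{block} $(qj,q(j+1)]$ is said to belong to the gap which contains its last element. Put
\[
a_j=\log\frac{|Df^{q(j+1)}(w_0)e_1|}{|Df^{qj}(w_0)e_1|}.
\]
Let $\bar a_j=q\lambda$ if the block belongs to a long gap, and $\bar a_j=\log^+\|Df^q(w_{qj})\|$ otherwise. By \eqref{growth}, $a_j\le\bar a_j\le q\lambda$. We claim that
\begin{equation}\label{loss}
\sum_{j<N}(\bar a_j-a_j)\le(r-1)\alpha\beta n+C\eta n .
\end{equation}

By Lemma~\ref{stable}(b), $\sum_{j_0\le l<j}(a_l-q\alpha)=S(qj)-S(qj_0)+O(1)$. Suppose that the blocks $j_0,\dots,j_1-1$ are those of a gap $(n',n'']$ of length $\ell$. Then $qj_0\in(n'-q,n']$ and $qj_1\in(n''-q,n'']$. By \eqref{wait},
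\begin{equation}\label{partial}
\sum_{j_0\le l<j}(a_l-q\alpha)\le Cq\quad\text{for }j_0\le j\le j_1,\qquad\sum_{j_0\le l<j_1}(a_l-q\alpha)\ge-Cq .
\end{equation}
As $\lambda=r\alpha$, this gap contributes at most $(r-1)\alpha\ell+Cq$ to \eqref{loss}. This accounts for the long gaps, and for the medium gaps with $\ell\ge q$.

Now let the block $j$ belong to a gap shorter than $q$. Let $T_j\le2q$ be the maximum of $T(f^tz)$ over the times $t$ of the block. By \eqref{wait}, on every initial part of the block the tangent vector is multiplied by at least $L^{-T_j}/C$. Since $|\det Df|\le1$, formula \eqref{triang} of the Appendix gives $\bar a_j-a_j\le C(\log q+T_j)$. Moreover $T_j$ is at most the length of a gap ending in $(qj,q(j+2)]$. Each gap occurs in this way for at most two values of $j$. So $\sum T_j\le N\ell_0+2\eta n+4qn/\ell_1\le C\eta n$. This proves \eqref{loss}.

\emph{Step 2: types.} The \emph{type} of $z$ consists of the positions of its long gaps and of the integers $\lfloor a_j\rfloor$ and $\lfloor\bar a_j\rfloor$. There are at most $n/\ell_1$ long gaps, hence at most $e^{\eta n}$ choices of positions. By \eqref{partial}, the nonnegative numbers $q\lambda-a_j$ have sum at most $CqN$. So there are at most $(Cq)^{2N}$ choices of integers, and at most $e^{C\eta n}$ types.

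\emph{Step 3: classes.} We split each type into \emph{classes}, so that two points of one class satisfy $|w_t-w'_t|\le\eps$ at all times $t\in(0,n]$ outside the long gaps. These times form at most $n/\ell_1+1$ intervals. By the choice of $n_0$, at most $e^{n((1-\beta)h_*+C\eta)}$ classes are needed. Alternatively, use the Bowen balls centered at a maximal $(n+1,\eps/2)$-separated subset of $\pi(E_i)$. By Misiurewicz's argument, this gives at most $e^{n(h_\mu(f_*)+\eta)}$ classes.

\emph{Step 4: covering one class.} By induction on $j\le N$, we cover the projection of a class by intervals on which $f^{qj}$ is a bounded curve of length at most $\eps$. We always discard the intervals which miss the class. At the start $C/\eps$ intervals suffice. To pass from $j$ to $j+1$, apply Lemma~\ref{repar} with $m=e^{\lfloor a_j\rfloor}$ and $\bar m=e^{\lfloor\bar a_j\rfloor+2}$. This multiplies the number of intervals by at most $Ce^{(\bar a_j-a_j)/(r-1)}$. It remains to control the lengths.

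If the block does not belong to a long gap, shrink each new interval to the closed convex hull of the points of the class which it contains. Its image under $f^{q(j+1)}$ then has length at most $2\eps$, and we cut it into four parts.

If the block belongs to a long gap, the step multiplies lengths by at most
\[
C\exp\Big(a_j-\frac{q\lambda-a_j}{r-1}\Big)=C\exp\Big(\frac r{r-1}(a_j-q\alpha)\Big).
\]
By \eqref{partial}, it suffices to cut each interval into $e^{Cq}C^{j_1-j_0}$ equal parts before the first block of the gap. The lengths then stay below $\eps$ throughout the gap.

By \eqref{loss}, we end with at most $e^{n(\beta\alpha+C\eta)}$ intervals. Since $n$ is a record, the last $n-qN$ iterates multiply the tangent vectors at points of the class by at least $1/C$. So a further subdivision, into a number of parts independent of $n$, yields $n$-regular intervals. Multiply by the numbers of types and classes, and let $\eta\to0$.
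\end{proof}

\begin{coro}\label{measures}
Let $\mu_i$ be ergodic measures of $f_i$ with $\liminf h_{\mu_i}(f_i)\ge h_*$. Then $h_{\mu_i}(f_i)\to h_*$, every accumulation point of $(\mu_i)$ is a measure of maximal entropy of $f_*$, and
\[
\lim_{\ell\to\infty}\ \limsup_{i\to\infty}\ \mu_i\{z:\ 0\text{ lies in a gap of $z$ longer than }\ell\}=0 .
\]
In particular $h(f_k)\to h(g)$.
\end{coro}

\begin{proof}
By Ruelle's inequality, $\mu_i(Z)>0$ for large $i$. Passing to a subsequence, assume that $\mu_i\to\mu$, that the entropies converge, and that for each $\ell$ the $\mu_i$-probability that $0$ lies in a gap of length $\ell$ converges to some $\beta_\ell$.

By the Brin--Katok theorem \cite{BK}, there are $\delta_i>0$ and a set $Y_i\subset Z$ of positive measure such that, for all large $n$, the $(n,\delta_i)$-Bowen balls centered in $Y_i$ have measure at most $e^{-n(h_{\mu_i}(f_i)-1/i)}$. By Egorov's theorem, we may assume that the empirical measures and the proportions of gaps converge uniformly on $Y_i$. There are arbitrarily large $n_i$ such that $E_i=Y_i\cap f_i^{-n_i}Y_i$ has measure at least $\mu_i(Y_i)^2/2$.

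The points of $Z$ which project into one $n$-regular interval are covered by $C(\delta_i)\,n$ sets of Bowen diameter less than $\delta_i$. Hence $\frac1{n_i}\log N_i\ge h_{\mu_i}(f_i)-2/i$ if $n_i$ is large enough. Proposition~\ref{cover} now shows that the entropies tend to $h_*$, that $\beta=0$ and that $h_\mu(f_*)=h_*$. The last claim follows with Lemma~\ref{horseshoe}.
\end{proof}

\section{The maximal entropy measure}\label{smme}

We keep the setting of Section~\ref{scov}, and add two assumptions.
\begin{enumerate}
\item[(H2)] $\lambda(\mu_g)<2h(g)$. For $r=2$ this follows from (H1).
\item[(H3)] Each $f_k$ extends to a $C^2$ diffeomorphism of the sphere for which no orbit returns to $Q$ after leaving it.
\end{enumerate}

\begin{theo}\label{stability}
For large $k$, the map $f_k|\Lambda_k$ has properties (1)--(3) of Theorem~\ref{main}, with $d$ dividing $d_g$.
\end{theo}

We first recall what we use from Buzzi, Crovisier and Sarig. Let $f$ be a $C^2$ diffeomorphism of a closed surface, and let $\mu,\mu'$ be ergodic measures of saddle type. Write $\mu\preceq\mu'$ if $W^u(z)$ and $W^s(z')$ have a transverse intersection for all $z$ and $z'$ in sets of positive $\mu$- and $\mu'$-measure. The measures are \emph{homoclinically related} if $\mu\preceq\mu'\preceq\mu$. This is an equivalence relation, and the measures of one class $X$ are supported in a common transitive compact set \cite{BCS1}. Let $h(X)$ be the supremum of their entropies. The \emph{period} of $X$ is the greatest common divisor of the periods of its periodic orbits.

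A \emph{$(\chi,\eps)$-Pesin block} is a set on which, for some $C$, all $j\in\Z$ and all $n\ge0$,
\[
\max\big(\|Df^n|E^s(f^jz)\|,\ \|Df^{-n}|E^u(f^jz)\|\big)\le Ce^{-\chi n+\eps|j|}.
\]
The class $X$ is \emph{strongly positively recurrent} if there is $\chi>0$ with the following property. For every $\eps>0$ there are $h_0<h(X)$ and a $(\chi,\eps)$-Pesin block whose measure is bounded away from zero over all $\mu\in X$ of entropy greater than $h_0$.

\begin{theo}[Buzzi--Crovisier--Sarig \cite{BCS1,BCS3}]\label{BCS}
Let $X$ be strongly positively recurrent, with period $d$ and $h(X)>0$. Then exactly one measure $\nu\in X$ has entropy $h(X)$. It is isomorphic to the product of a Bernoulli shift and a cyclic permutation of $d$ points. Its ergodic components for $f^d$ are exponentially mixing, and it satisfies the central limit theorem.
\end{theo}

\subsection{Homoclinic relations}

\begin{prop}\label{related}
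There is $\eta>0$ such that, for large $k$, all ergodic measures on $\Lambda_k$ of entropy greater than $h(g)-\eta$ are homoclinically related.
\end{prop}

\begin{proof}
Otherwise, along a subsequence, there are measures $\mu_k\not\preceq\mu_k'$ of entropy at least $h(g)-o(1)$. By Corollary~\ref{measures}, both sequences converge to $\mu_g$.

By (H2), there are $q$ and $c>0$ such that $\frac1q\int\log^+|(g^q)'|\,d\mu_g<2h(g)-3c$. By Ruelle's inequality, the function $\psi$ of Lemma~\ref{unstable} satisfies $\int\psi\,d\mu_k\ge2c$ for large $k$. By \eqref{pliss}, that lemma applies on a set of $\mu_k$-measure at least $t:=c/(2\log L)$.

Choose $\kappa'$ so that the $\kappa'$-expanding points have measure greater than $1-t/4$ for $\mu_k$ and $\mu_k'$. We obtain compact sets $U_k$ and $U_k'$ of $\kappa'$-expanding points such that $\mu_k(U_k)\ge t/2$, $\mu_k'(U_k')\ge1-t/4$, and Lemma~\ref{unstable} applies on $U_k$. We may assume that each of these sets is the support of the corresponding restricted measure.

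Along a subsequence they have Hausdorff limits, of $\mu_g$-measure at least $t/2$ and $1-t/4$. These limits intersect. So $U_k$ and $U_k'$ have subsets of positive measure which lie in a common ball of radius $o(1)$. By Lemmas~\ref{stable} and~\ref{unstable}, with $\rho$ small and fixed, the unstable curves of the first subset cross the stable curves of the second one transversally. Hence $\mu_k\preceq\mu_k'$, a contradiction.
\end{proof}

Fix a large $k$, write $f=f_k$, and let $X$ be the class of these measures. By (H3), a transitive set which meets $\Lambda_k$ is contained in $\Lambda_k$. So all the measures of $X$ live on $\Lambda_k$, and $h(X)=h(f)$. Apply Lemma~\ref{horseshoe} with $\eta/2$ to two consecutive multiples of $d_g$. The measures of both basic sets belong to $X$. Hence the period $d$ of $X$ divides $d_g$.

\subsection{Strong positive recurrence}

Let $\eps>0$ be small. Apply Corollary~\ref{measures} to the constant sequence $f$. It gives $\ell$ and $h_0\in(\chi_0,h(f))$ such that every ergodic $\mu$ of entropy greater than $h_0$ satisfies $\mu(Y)\le\eps/4$. Here $Y$ is the set of points for which $0$ lies in a gap longer than $\ell$.

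By the maximal inequality, the following holds on a set of $\mu$-measure at least $1/2$: for all $n\geq0$, each of the time intervals $[0,n]$ and $[-n,0]$ contains at most $\eps(n+1)$ visits to $Y$. Such a point $z$ is not in $Y$. If $j$ lies in a gap of $z$ of length $\ell'>\ell$, then $\ell'\le\eps(|j|+\ell'+1)$. Therefore
\begin{equation}\label{block}
T(f^jz)\le\ell+1+2\eps|j|\qquad\text{for all }j\in\Z .
\end{equation}

The set defined by \eqref{block} does not depend on $\mu$. Put $\eps'=2\eps\log L$. On this set, \eqref{wait} gives
\[
\|Df^{-n}|E^u(f^jz)\|\le Ce^{-\alpha n+\eps'|j|}.
\]
By formula \eqref{angle} of the Appendix, the sine of the angle between $E^s$ and $E^u$ at $f^jz$ is at least $e^{-2\eps'|j|}/C$, and
\[
\|Df^n|E^s(f^jz)\|\le C\sup|\det Df|^n\,e^{-\alpha n+3\eps'(|j|+n)}\le Ce^{-\alpha n+3\eps'|j|}.
\]
So this set is an $(\alpha,3\eps')$-Pesin block, and $X$ is strongly positively recurrent. Every ergodic measure of maximal entropy belongs to $X$. Thus Theorem~\ref{BCS} gives properties (1) and (2).

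\subsection{Periodic points}

Let $\chi_0\le\chi<h(f)$.

\begin{lemm}\label{onepoint}
For large $n$, two points $z,z'\in Z\cap\Per_n^\chi$ whose projections lie in one $n$-regular interval are equal.
\end{lemm}

\begin{proof}
Let $w,w'$ be the projections, and put $D=|f^nw-f^nw'|\le\eps_1$. By regularity,
\[
f^nw'-f^nw=\pm|w'-w|\,\big(Df^n(w)e_1+O(\eps_1m_n)\big).
\]
In particular $|w-w'|\le Ce^{-\chi n}D$. Both $w$ and $f^nw$ lie in $\mathcal B(z)$, and $m_{n+j}=m_nm_j$. So, for $\eps_1$ small, Lemma~\ref{stable}(b) gives
\[
|Df^j(f^nw)(f^nw'-f^nw)|\ge m_jD/C,\qquad|Df^j(w)(w'-w)|\le Cm_je^{-\chi n}D .
\]
On the other hand, $f^{n+j}w'-f^{n+j}w$ and $f^jw'-f^jw$ differ by at most $8\rho M^{-8j}$. Apply Taylor's formula, with $\|D^2f^j\|\le L^{3j}$ and $m_j\ge\kappa^j$. As long as $M^{3j}D$ is small, it gives
\[
D\le C(M^{-7j}+M^{3j}D^2).
\]
Hence there is $c>0$ such that $D\le cM^{-3j}$ implies $D\le2CM^{-7j}$. For $j$ beyond a fixed value $j_0$, the latter implies $D\le cM^{-3(j+1)}$. If $\eps_1\le cM^{-3j_0}$, induction gives $D=0$. Then $w=w'$, so the periodic points $z$ and $z'$ are forward asymptotic, hence equal.
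\end{proof}

Every orbit in $\Per_n^\chi$ meets $Z$, at a point for which $n$ is a record. The space of pairs $(\mu,(\beta_\ell)_\ell)$ is compact and metrizable. So from any sequence of subsets of $Z\cap\Per_n^\chi$ we can extract, without lowering the upper exponential growth rate, sets $E_i$ satisfying the assumptions of Proposition~\ref{cover}. By Lemma~\ref{onepoint}, $\#E_i\le N_i$.

It follows that $\limsup\frac1n\log\#\Per_n^\chi\le h(f)$. It also follows that, for every neighborhood $\mathcal V$ of $\nu$, the points of $\Per_n^\chi$ whose orbit measure is outside $\mathcal V$ have upper growth rate strictly less than $h(f)$.

For the lower bound let $\eta>0$ be small. By Katok's theorem \cite[Supplement]{KH}, there is a horseshoe $\Gamma$ related to $\nu$, of entropy greater than $h(f)-\eta$, on which all unstable exponents exceed $\chi+\eta$. It lies in a basic set $\Gamma'$ of period $d$, obtained by adding finitely many periodic orbits of $X$ and transverse connections. For large $n\in d\mathbb N$, close up in $\Gamma'$ the orbit segments of $\Gamma$ of length $n-O(1)$. This gives at least $e^{n(h(f)-2\eta)}$ points of $\Per_n^\chi$. Property (3) follows, and Theorem~\ref{stability} is proved.

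\subsection{Proof of Theorem \ref{main}}

We may assume that $r\le3$. Suppose that the theorem fails for a sequence $f_k=f_{a_k,B_k}$ with $\|B_k\|_{C^r}\le b_k\to0$ and $a_k\to a\in\mathcal A$. After dividing the coordinate $y$ by $\sqrt{b_k}$, the maps $f_k$ converge in $C^r$ to $P_a$ on $[-3,3]\times[-1,1]$. The supports of their invariant measures accumulate only on the chain recurrent set of $P_a$.

\emph{Case $a\ge0$.} This set consists of at most two fixed points. Near each of them, either $f_k$ is a contraction or Lemma~\ref{monotone} applies. So $h(f_k)=0$ for large $k$, which is excluded.

\emph{Case $a<-2$.} The map $P_a$ is expanding on its Cantor set of bounded orbits. For large $k$, the map $f_k$ is a hyperbolic horseshoe, and (1)--(3) are classical, with $d=1$ \cite{Bow,KH}.

\emph{Case $a=-2$.} Then $r>2$. We have $h(P_a)=\lambda(\mu_{P_a})=\log2$ and $\lambda(P_a)=\log4$. So (H1) and (H2) hold with $I=[-2.1,2.1]$. For (H3), compose $f_k$ with a horizontal diffeomorphism which is the identity for $x\le2.5$ and maps $\{x\le8\}$ into $\{x<3\}$. The new map agrees with $f_k$ on $Q$ and sends $[-3,3]\times[-1,1]$ into its interior. An orbit which leaves $Q$ stays in $\{x>2.1\}$. As any $C^2$ embedding of a rectangle extends to a diffeomorphism of the sphere, (H3) holds. Theorem~\ref{stability} gives (1)--(3) with $d=1$.

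\emph{Case $-2<a<0$.} The chain recurrent set consists of the positive fixed point, to which Lemma~\ref{monotone} applies, and of a subset of $[a,P_a(a)]$. Affine changes of the coordinate $x$ turn $f_k$ into normalized maps $F_k$ converging to $1+ax^2\in\cU$. So it suffices to study the cores $\Lambda(F_k)$.

Let $n_k$ and the limit $g$ be given by Corollary~\ref{reduction}. For small $\tau'>0$, the map $g$ sends $I'=[-\frac{1+s}2,1+\tau']$ into its interior. So (H3) holds for $R^{n_k}F_k$ on $I'\times[-1,1]$, where the maximal invariant set is the core. By Proposition~\ref{twoh}, (H1) and (H2) hold with $r=2$. By Theorem~\ref{stability}, $R^{n_k}F_k$ satisfies (1)--(3) with a period $d'\in\{1,2\}$.

By Lemma~\ref{dyn}(b), $f_k$ permutes cyclically $2^{n_k}$ disjoint compact sets, and the return map is $C^2$-conjugate to $R^{n_k}F_k$ on its core. All the other ergodic measures sit on periodic orbits of bounded period. Among the latter, those with an exponent at least $\chi>0$ form a compact set of saddles, hence a finite set. So (1)--(3) hold for $f_k$ with $d=2^{n_k}d'$.

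If $a\le-1.55$, then $n_k=0$. Moreover $a$ lies beyond the band-merging parameter $-1.5436\ldots$, so that $h(P_a)>\frac12\log2$ and $d=1$.

In every case we have reached a contradiction.\qed

\section{The exceptional parameter}\label{scounter}

We prove Theorem~\ref{counter}. As in Buzzi's examples \cite{Buz}, we create entropy by rapid oscillations along a flat homoclinic tangency. Here the oscillations must affect only the orbits of one trapping region.

Let $g$ be a smooth map, $C^3$-close to $P=P_{-2}$ and equal to it outside $[\frac32,3]$, with $g(2)=2$ and $\lambda_0:=g'(2)>4$. Fix $\log2<\sigma<\sigma'<\frac12\log\lambda_0$. We consider recurrences
\begin{equation}\label{rec}
x_{j+1}=g(x_j)+E(x_j,x_{j-1}),
\end{equation}
with $E$ smooth and small on $[-10,10]^2$. Suppose that $\inf\partial_2E>0$, and put $\tilde E(x,u)=g(x)-P(x)+E(x,u)$. In the coordinates $(x_j,\tilde E(x_j,x_{j-1}))$, the recurrence is the diffeomorphism $f_{-2,B}$ with
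\[
B(x,y)=\big(0,\ \tilde E(P(x)+y,x)\big).
\]
So $\|B\|_{C^2}\le b$ if $g-P$ and $E$ are $C^2$-small.

Now use instead the coordinates $(x_j,E(x_j,x_{j-1}))$ and rescale the second one. Since $h(g)=\log2$ and $\lambda(g)<3\log2$, Corollary~\ref{measures} applies with $r=3$. It shows that
\begin{equation}\label{small}
\text{the entropy of \eqref{rec} lies in $(0,\sigma)$ if $E$ is small enough in $C^3$.}
\end{equation}

We first build a function $E(x,u)=\sum_{j=0}^{m-1}\varphi_j(x)\,\omega_j(u)$, with bump functions $\varphi_j\ge0$ and nondecreasing $\omega_j$. The constants are chosen in the following order: $m$ large, $\xi$ and $\eta$ small, $\rho$ small, $n$ large, $\eps$ small.

\paragraph{An orbit through two folds.}
Let $g_-^{-1}$ and $g_+^{-1}$ be the left and right inverse branches of $g$. For $\xi>0$, put
\[
p_m=\xi,\quad p_{m-1}=g_-^{-1}(\xi),\quad p_j=g_+^{-1}(p_{j+1})\ \ (2\le j\le m-2),\quad p_1=g_-^{-1}(p_2)=:-2+\delta .
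\]
Then $\delta>0$ is small, and we take $\xi\ll\delta$. The points $p_j$ stay away from the compact set $\Gamma=\{\pm2\}\cup\{g_+^{-i}(0):i\ge1\}$.

Let $\varphi_0$ be a fixed bump function, supported in $[-\frac15,\frac15]$ and equal to $1$ near $0$. For $1\le j<m$, let $\varphi_j$ equal $1$ near $p_j$. The supports are taken disjoint from each other and from $\Gamma$, with $\operatorname{supp}\varphi_1\subset(-2+\delta/2,-1)$. For $2\le j<m$, put $\omega_j(u)=\eta(u-p_{j-1})$ with $\eta>0$.

Start from $x_1=p_1+v$ and $x_2=g(x_1)+w$. Near $(0,0)$, the map $(v,w)\mapsto(x_{m-1},x_m)$ is a local diffeomorphism, and it sends $(0,0)$ to $(p_{m-1},\xi)$. Put $\kappa=-2\xi\,\partial_vx_m/\partial_vx_{m-1}$, evaluated at $(0,0)$. This number is close to $2\xi|g'(p_{m-1})|$, so it is positive and of order $\xi$.

Let $\omega_0$ be nondecreasing, with $C^3$ norm $O(\delta)$, equal to $-\xi^2+\kappa(u-p_{m-1})$ for $u\le-1$ and to $\delta$ for $u\ge1$. Then
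\[
\Theta(v,w):=x_{m+1}+2=x_m^2-\xi^2+\kappa(x_{m-1}-p_{m-1}).
\]
At the origin we have $\Theta=\Theta_v=0$ and $\Theta_{vv}=2(\partial_vx_m)^2+O(\xi)>0$. Also $\Theta_w\ne0$, because $\kappa\neq0$ makes $\Theta$ a submersion. So the equation $\Theta(v,w)=y$ has a smooth solution $w=\zeta(v,y)$, and $\zeta(v,0)=cv^2+O(v^3)$ with $c\ne0$.

\paragraph{A flat tangency and its oscillations.}
Let $V=[\rho,2\rho]$ if $c>0$, and $V=[-2\rho,-\rho]$ otherwise. Near $V$, the function $\zeta(t^2,0)=ct^4+O(t^6)$ has positive derivative. Cutting off this derivative at scale $\rho$, we extend the function to a nondecreasing $\psi$ with $\|\psi\|_{C^3}=O(\rho)$.

Let $t_0$ be the midpoint of $V$. Let $0\le\vartheta\le1$ be supported in $\operatorname{int}V$ and equal to $1$ on the middle half of $V$. Let $\vartheta_1$ equal $1$ on $V$ and be supported where $\psi'>0$. For $s\in[0,1]$, put
\begin{gather*}
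U_s(t)=t_0+\tfrac14s\rho\,\vartheta(t)\sin(e^{\sigma'n}t),\qquad G=g_-^{-1}\circ g_+^{-(n-1)},\\
\omega_1^s(t)=\psi(t)+\vartheta_1(t)\big[\zeta\big(t^2,G(U_s(t))+2\big)-\zeta(t^2,0)\big].
\end{gather*}
Near $0$ we have $\|G+2\|_{C^3}=O(\lambda_0^{-n})$. Hence, as $n\to\infty$,
\[
\sup_s\|\omega_1^s-\psi\|_{C^2}=O(\lambda_0^{-n}e^{2\sigma'n})\to0,\qquad\|\omega_1^0-\psi\|_{C^3}\to0 .
\]
In particular $\omega_1^s$ is nondecreasing. We take $\omega_1=\omega_1^s$.

Suppose that $(x_0,x_{-1})\in\Delta:=V\times[1,2]$. Then $x_1=p_1+x_0^2$ and $x_{m+1}=G(U_s(x_0))$. The next $n$ steps take place near $\Gamma$, where $E=0$. So after $N=m+n+1$ steps the orbit returns to the interior of $\Delta$, by the map
\[
(t,u)\mapsto\big(U_s(t),\ g_+^{-1}(U_s(t))\big).
\]
For $s=0$ this map is constant. The map $U_1$ has an expanding horseshoe with at least $c'e^{\sigma'n}$ branches, where $c'>0$ does not depend on $n$. For large $n$ this number exceeds $e^{\sigma N}$.

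\paragraph{Two measures.}
Add $\eps u$ to $E(x,u)$, with $\eps>0$ very small. We obtain a continuous family $(f_s)$ of $C^\infty$ H\'enon-like diffeomorphisms with $\|B\|_{C^2}\le b$, for which $\Delta$ is still trapping. Let $h_\Delta(s)$ be the entropy of $f_s$ on the orbit of $\Delta$. Then $h_\Delta(0)=0$ and $h_\Delta(1)>\sigma$. The function $h_\Delta$ is continuous, by the theorems of Katok, Yomdin and Newhouse on the entropy of $C^\infty$ surface diffeomorphisms \cite{Kat,Yom,New}.

The bounded orbits which avoid $\Delta$ do not depend on $s$. Indeed, $s$ enters \eqref{rec} only when $x_{j-1}\in V$ and $x_j\in\operatorname{supp}\varphi_1$. In that case $x_{j-2}$ is close to $\pm\sqrt2$. The negative sign would give $x_j=-2+O(\rho^2+\xi+\eps)<-2+\delta/2$, which is impossible. So $(x_{j-1},x_{j-2})\in\Delta$.

By \eqref{small}, $0<h(f_0)<\sigma$. By \cite{New}, $f_0$ has an ergodic measure of maximal entropy. This measure does not charge $\Delta$. So it defines an invariant measure of every $f_s$, whose entropy is maximal among the measures which do not charge $\Delta$.

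Choose $s$ such that $h_\Delta(s)=h(f_0)$. Then $h(f_s)=h(f_0)$. By \cite{New} again, the orbit of $\Delta$ carries a second ergodic measure with this entropy.\qed

\appendix
\section{Proofs on the stable and unstable curves}\label{app}

Put $b=\sup|\det Df|$, which tends to $0$ as $k\to\infty$. Let $v$ be a unit vector at $z$, and put $m_j=|Df^j(z)v|$. In direct orthonormal frames whose first vectors point along $Df^j(z)v$, all the derivatives are triangular. By induction,
\begin{equation}\label{triang}
Df^j(z)=\begin{pmatrix}m_j&m_jc_j\\0&\det Df^j(z)/m_j\end{pmatrix},\qquad c_0=0,\qquad|c_{j+1}-c_j|\le\frac{Lb^j}{m_jm_{j+1}} .
\end{equation}
If $v$ spans $E^u(z)$, then $E^s(z)$ is spanned by $v^\perp-(\lim c_j)\,v$. So the angle $\angle(z)$ between these two lines satisfies
\begin{equation}\label{angle}
\frac1{\sin\angle(z)}\le1+L\sum_{j\ge0}\frac{b^j}{m_jm_{j+1}},\qquad\|Df^j|E^s(z)\|\le\frac{b^j}{m_j\sin\angle(f^jz)} .
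\end{equation}
Write $z_j=f^jz$ and $f(z_j+w)=z_{j+1}+Df(z_j)w+N_j(w)$. Then $N_j(0)=0$ and $\|DN_j(w)\|\le L|w|$.

\begin{proof}[Proof of Lemma~\ref{stable}]
Put $\theta=M^{-8}$, and assume that $bM^3\le\theta$. Since $\kappa^j\le m_j\le L^j$, formula \eqref{angle} shows that the projections $\Pi_i^s,\Pi_i^u$ of the splitting at $z_i$ have norm at most $CM^{2i}$. It follows that, for $i,j\geq0$,
\begin{equation}\label{green}
\|Df^{j-i}\Pi_i^u\|\le CM^{2i}\,\frac{m_j}{m_i},\qquad\|Df^{j-i}\Pi_i^s\|\le CM^{5i}(bM^3)^{j-i}\quad\text{if }j\ge i.
\end{equation}

Let $v$ and $e$ be unit vectors of $E^u(z)$ and $E^s(z)$. As $k\to\infty$, we have $|\partial_yf|=o(1)$ and $|Df(z)e|=o(1)$, while $|Df(z)v|\ge\kappa$. This proves (c), and shows that we can take $e=(0,1)+o(1)$.

Consider sequences $w=(w_j)_{j\ge0}$ with the norm $\sup_j\theta^{-j}|w_j|$, and the equation
\[
w_j=t\,Df^j(z)e+\sum_{1\le i\le j}Df^{j-i}\Pi_i^sN_{i-1}(w_{i-1})-\sum_{i>j}Df^{j-i}\Pi_i^uN_{i-1}(w_{i-1}).
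\]
Each solution gives an orbit $(z_j+w_j)$. By \eqref{green}, the two sums are bounded by
\[
C\|w\|^2\Big(\sum_{i\le j}M^{5i}\theta^{j+i}+\sum_{i>j}M^{3i}\theta^{2i}\Big)\le C\|w\|^2\theta^j .
\]
In the same way, they define a $C^1$ operator whose derivative has norm at most $C\|w\|$. For $|t|\le\rho$, the contraction principle gives a solution of norm at most $2\rho$. It is $C^1$ in $t$, and $\partial_tw_0=e+O(\rho)$. This proves (a).

Decomposing $e_1$ along $v$ and $e$, we get $m_j/2\le|Df^j(z)e_1|\le\|Df^j(z)\|\le Cm_j$. For a point $w\in\mathcal B(z)$ we have
\[
Df^j(w)-Df^j(z)=\sum_{i=1}^jDf^{j-i}(z_i)\,\big[Df(f^{i-1}w)-Df(z_{i-1})\big]\,Df^{i-1}(w).
\]
By \eqref{green}, $\|Df^{j-i}(z_i)\|\le CM^{6i}m_j/m_i\le CM^{7i}m_j/m_{i-1}$. Hence
\[
\frac{\|Df^j(w)-Df^j(z)\|}{m_j}\le C\rho\sum_{i=1}^jM^{-i}\,\frac{\|Df^{i-1}(w)\|}{m_{i-1}} .
\]
By induction the left side is $O(\rho)$, which proves (b).
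\end{proof}

\begin{proof}[Proof of Lemma~\ref{unstable}]
Put $\Xi_j=\frac1q\sum_{i=1}^j\log^+\|Df^q(z_{-i})\|$ and $\theta_j=e^{-(\Xi_j+cj)/2}\leq 1$. The hypothesis says that $m_{-j}\le\theta_j$. Cut an orbit segment into blocks of length $q$ in the $q$ possible ways, and average. This gives $\|Df^{i-j-1}(z_{-i+1})\|\le L^{2q}e^{\Xi_i-\Xi_j}$ for $i>j\geq0$.

Let $v$ be a unit vector of $E^u(z)$. Consider sequences $w=(w_{-j})_{j\ge0}$ with the norm $\sup_j|w_{-j}|/\theta_j$, and the equation
\[
w_{-j}=t\,Df^{-j}(z)v+\sum_{i>j}Df^{i-j-1}(z_{-i+1})\,N_{-i}(w_{-i}).
\]
The sum is bounded by $C\|w\|^2e^{-\Xi_j}\sum_{i>j}e^{-ci}\le C\|w\|^2\theta_j$. The same estimate bounds its derivative by $C\|w\|$. As before, for $|t|\le\rho$ we obtain a solution which is $C^1$ in $t$, with $\partial_tw_0=v+O(\rho)$. The points $z_{-j}+w_{-j}$ form a backward orbit which approaches that of $z$ exponentially fast. So the curve $t\mapsto z+w_0(t)$ lies in $W^u(z)$.
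\end{proof}

\end{document}
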